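\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\bfA}{\mathbf A}
\newcommand{\bfP}{\mathbf P}
\newcommand{\bfN}{\mathbf N}
\newcommand{\bfZ}{\mathbf Z}
\newcommand{\bfQ}{\mathbf Q}
\newcommand{\bfR}{\mathbf R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calX}{\mathcal X}
\newcommand{\gtX}{\mathfrak X}
\newcommand{\gtp}{\mathfrak p}
\newcommand{\kcirc}{k^\circ}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\veps}{\varepsilon}

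\begin{document}

\title{Altered uniformization of affinoid spaces by finite coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a non-archimedean field of residue characteristic $p>0$. We show that, after a finite extension of $k$, every quasi-smooth strictly $k$-affinoid space has a finite flat covering with a polystable formal model. If the cotangent bundle is trivial, the covering can be taken \'etale of $p$-power degree. This gives a global form of M. Temkin's altered local uniformization theorem, and strengthens that theorem for all compact quasi-smooth strictly analytic spaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $X$ be a compact quasi-smooth strictly analytic space over a complete non-trivially valued field $k$. Extending a result of Hartl \cite{Hartl}, Temkin proved in \cite[Theorem~3.4.1]{Tem} that after a finite extension $l/k$ the space $X_l$ has a quasi-\'etale covering by affinoid spaces with strictly semistable formal models. He conjectured that affinoid domains of $X_l$ suffice. This local uniformization conjecture is known in residue characteristic zero, see \cite[\S1.1.2]{temheight}, so we assume throughout that the residue characteristic is $p>0$.

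The covering in Temkin's theorem is local in a very fine topology, and its degrees are not controlled. Zavyalov \cite{Zav} refined it to a family of Galois torsors with polystable models. These torsors live over the members of an admissible covering of $X_l$ produced by the proof, and their degrees are again arbitrary. In the algebraic setting, Adiprasito, Liu, Pak and Temkin \cite[Theorem~5.2.19]{ALPT} constructed polystable alterations of $p$-power degree, but on the generic fiber these need not be finite or \'etale.

We obtain coverings that are finite over a whole affinoid space. Let $X$ be quasi-smooth and strictly affinoid, of pure dimension $d$. By Theorem~\ref{berth}, there are a finite extension $l/k$ and a finite flat covering $f\colon X'\to X_l$ such that $X'$ has a polystable formal model and is a finite union of affinoid domains with strictly semistable models. Moreover:
\begin{itemize}
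\item if $X$ carries $d-1$ everywhere independent one-forms, for example if $\Omega_X$ is trivial, then $f$ can be taken \'etale of degree a power of $p$;
\item if $X$ has a quasi-smooth morphism to $\bfA^{d-1}$, then $f$ can be taken \'etale and Galois.
\end{itemize}

Both conditions hold on a neighborhood of any point. So, for an arbitrary compact quasi-smooth strictly analytic space, the conclusion of Temkin's conjecture holds after passing to finite \'etale coverings of $p$-power degree of finitely many affinoid domains. When the space is good, the interiors of these domains can be made to cover it. This is Corollary~\ref{localcor}, and it contains Temkin's theorem in positive residue characteristic.

\subsection{The method}
As in \cite{dJ}, \cite{Tem} and \cite{Zav}, we fiber the space in curves and induct on the dimension, using the stable modification theorem of \cite{temst} and \cite{temrz}. There are two reasons why this argument has so far been local.

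First, stable modification requires a quasi-\'etale covering of the base. We show that over a polydisc a finite \'etale covering does the same job, and that its wild ramification can be removed by a finite \'etale covering of $p$-power degree. The source of these coverings is the polynomial $g^p-\veps T$. Polynomials of this kind go back to Abhyankar, and were used by Kedlaya \cite{Ked} and Achinger \cite{Ach}. As in \cite{Ach}, mixed characteristic is reached by tilting. Separating the wild and tame parts and then dividing by the tame group is the strategy of Gabber \cite{IT} and Temkin \cite{temtame}.

Second, the fibration itself exists only locally. Sufficiently many independent one-forms yield a global fibration on a finite \'etale covering. In general Chern classes obstruct this, and we remove them by a ramified covering assembled from the constructions of Bloch--Gieseker \cite{BG} and Kresch--Vistoli \cite{KV}.

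\subsection{Structure of the paper}
Section~\ref{coversec} constructs the coverings of polydiscs. Section~\ref{algsec} proves the algebraic form of our result, Theorem~\ref{mainth}, and Section~\ref{ansec} passes to analytic spaces.

\subsection{Future research}
We do not prove the local uniformization conjecture: our \'etale coverings have $p$-power degree rather than degree one. We also do not know whether the global covering can be made \'etale without a hypothesis on one-forms.

\section{Finite \'etale coverings of polydiscs}\label{coversec}

\subsection{Conventions}

\subsubsection{The base}
In Sections \ref{coversec} and \ref{algsec} the field $k$ is algebraically closed, valued of height one, and of residue characteristic $p>0$. It need not be complete. Fix $\pi\in k$ with $0<|\pi|<1$ and put $S=\Spec(\kcirc)$. We write $X_\eta$ and $X_s$ for the generic and closed fibers of an $S$-scheme $X$.

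We use the terminology of \cite{Tem}. An $S$-scheme is \emph{admissible} if it is flat and of finite type. It is then of finite presentation by \cite[I.3.4.7]{RG}, and if $X_\eta$ is smooth, its normalization is finite by \cite[Theorem~3.5.5]{temst}. An \emph{$\eta$-modification} is a proper morphism of admissible schemes inducing an isomorphism of generic fibers. A morphism $W\to X$ of admissible schemes is a \emph{$\tau$-covering} if $W_\eta\to X_\eta$ is \'etale and the following holds. If $V$ is a valuation ring with algebraically closed fraction field, then any morphism $\Spec(V)\to X$ taking the generic point to $X_\eta$ lifts to $W$.

\subsubsection{Shrinking}
A \emph{shrinking} of an affine admissible scheme $X=\Spec(A)$ is an affine \'etale $X$-scheme that is isomorphic to $X$ modulo $\pi$. When we shrink $X$, all $X$-schemes are pulled back. This does not change $\pi$-adic completions. The limit of all shrinkings is the spectrum of the henselization $A^h$ along $\pi$. Henselization commutes with finite base change. Hence, if $X_1\to X$ is finite, any shrinking of $X_1$ is dominated by the pullback of a shrinking of $X$.

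\subsubsection{Actions}
An action of a finite group on a scheme is \emph{free} if all inertia groups are trivial. It is \emph{tame} if the order of the inertia group of each point is invertible at that point.

\subsection{The universal covering}\label{univsec}
For the rest of this section, $Y=\Spec(A)=\bfA^n_S$ and $\calA=\widehat A[1/\pi]$ is the Tate algebra over $\widehat k$. By a \emph{covering} of a ring we mean a finite \'etale algebra of constant positive degree. Coverings of $\calA$ and of $A^h[1/\pi]$ form equivalent categories \cite[Proposition~5.4.53]{GR}.

Let $\Lambda$ be either the set of all positive integers or the set of powers of $p$. A \emph{$\Lambda$-covering} is a covering whose degree lies in $\Lambda$. Starting from $\calA$, form the tensor product of representatives of all $\Lambda$-coverings, repeat this countably many times, and take the union. The resulting ring is a filtered union of $\Lambda$-coverings $\calA_i$ of $\calA$, and each of its own $\Lambda$-coverings has a section. Let $R$ be its completion for the spectral norm. Let $B_i$ be the covering of $A^h[1/\pi]$ corresponding to $\calA_i$, and put $B_\infty=\colim B_i$.

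\begin{lem}\label{closedlem}
For any $y\in\calM(R)$, the field $\calH(y)$ has no non-trivial finite extension whose degree lies in $\Lambda$.
\end{lem}
\begin{proof}
The ring $R^\circ$ is the completion of $\bigcup_i\calA_i^\circ$. So any covering of $R$ descends to some $\calA_i$ by \cite[Lemma~7.5]{Sch}, and therefore any $\Lambda$-covering of $R$ has a section.

Choose $\varpi\in k$ with $|p|<|\varpi|<1$. For $a\in\calA_i^\circ$, the polynomial $T^p-\varpi T-a$ defines a covering of degree $p$. Indeed, $T$ is power-bounded, so the derivative $-\varpi(1-\varpi^{-1}pT^{p-1})$ is invertible. Thus $a$ is a $p$-th power in $R^\circ/\varpi$, and $R$ is perfectoid.

Tilting identifies the coverings of $R$ and $R^\flat$, preserving degrees. It also takes $y$ to a point $y^\flat$ with $\calH(y^\flat)=\calH(y)^\flat$, and these two residue fields have the same absolute Galois group. See \cite[Theorems 3.7, 5.25, 7.9 and Corollary~6.7]{Sch}.

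Suppose, then, that the perfect field $F=\calH(y^\flat)$ has an extension of degree $m\in\Lambda$ with $m>1$. The fraction field of the image of $R^\flat$ is dense in $F$. By Krasner's lemma and after clearing denominators, there is a monic $g\in R^\flat[T]$ of degree $m$ that is irreducible over $F$. For $\veps\in\widehat k^\flat$ with $0<|\veps|\le1$, the monic polynomial $g^p-\veps T$ has degree $pm\in\Lambda$ and derivative $-\veps$. Hence it has a root in $R^\flat$. The images $\theta_\veps\in F$ of these roots are bounded, and $|g(\theta_\veps)|^p=|\veps\theta_\veps|$ tends to zero with $\veps$. Since $F$ is complete, $g$ has a root in $F$, a contradiction.
\end{proof}

\subsection{Models}

\subsubsection{Definition}
A \emph{model} of a covering $B$ of $A^h[1/\pi]$ is an $S$-flat, finitely presented, projective $A^h$-scheme with generic fiber $\Spec(B)$. Each model descends to an admissible scheme over a shrinking of $Y$. Consequently, normalizations and admissible blow-ups of models are models. Any finite set of models is dominated by a single one, obtained by closing up the generic fiber in their product. In particular, if a finite group acts on $B$ over $A^h$, then normal equivariant models are cofinal.

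Fix $B$. The models of all the coverings $B\otimes B_i$ form a cofiltered system. Suppose that non-empty closed subsets of their closed fibers are given, and that the transition maps take these subsets into one another. By compactness of the constructible topology, there is then a compatible family of points in these subsets.

\begin{lem}\label{vallem}
Let $z_Z\in Z_s$ be a compatible family of points on the models $Z$ of the coverings $B\otimes B_i$. Put $O=\colim\calO_{Z,z_Z}$ and $\gtp=\bigcap_m\pi^mO$.

(i) We have $\gtp=\pi\gtp$, and $V=O/\gtp$ is a valuation ring. Its fraction field is $V[1/\pi]$, and it is the residue field of a prime of $B\otimes B_\infty$.

(ii) Let $K\subseteq V[1/\pi]$ be the subfield generated by the image of $B_\infty$. Then the completion of $K$ is $\calH(y)$ for some $y\in\calM(R)$.
\end{lem}
\begin{proof}
The local ring $O$ has no $\pi$-torsion, so $\gtp=\pi\gtp$. A finitely generated ideal of $O$ containing a power of $\pi$ becomes invertible on an admissible blow-up of some $Z$. Hence it is generated by one member of any given set of its generators. Applying this to $(a,\pi^m)$ shows that $O\setminus\gtp$ consists of the divisors of the powers of $\pi$. Applying it again shows that any two such elements are comparable by divisibility. This proves (i), because $O[1/\pi]$ is a localization of $B\otimes B_\infty$.

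Every non-zero element of $V$ divides a power of $\pi$, so the topology of $V[1/\pi]$ is defined by a real valuation extending that of $k$. It is bounded by $1$ on $A^h$, and hence extends to each $\calA_i$ and to $R$. This gives the point $y$ of (ii).
\end{proof}

\subsection{Splitting and taming}

\begin{prop}\label{splitprop}
Let $W\to Y$ be a $\tau$-covering. There is a torsor $B$ over $A^h[1/\pi]$ under a finite group $H$, and a model $Z$ of $B$, such that $Z\to Y$ lifts to $W$ \'etale-locally on $Z$.
\end{prop}
\begin{proof}
Let $\Lambda$ be the set of all positive integers, and let $Z$ run over the models of the $B_i$. Call $z\in Z_s$ \emph{bad} if no \'etale neighborhood of $z$ has a $Y$-morphism to $W$. Bad points form a closed set, and transition maps take bad points to bad points.

Assume that every $Z$ has a bad point. Choose a compatible family of bad points, and let $O,\gtp,V,K$ be as in Lemma~\ref{vallem}, so that $K=\Frac(V)$. The completion of $K$ is algebraically closed by Lemma~\ref{closedlem}. The fraction field $K^h$ of the henselization $V^h$ is also henselian for the real valuation, so it is separably closed.

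Extend $V^h$ to a valuation ring of the algebraic closure of $K^h$. The resulting point of $Y$ lifts to $W$. The lift is $K^h$-rational because $W_\eta\to Y_\eta$ is \'etale. We thus get an $A$-homomorphism $C\to V^h$ for some affine open $\Spec(C)\subseteq W$.

Put $J=\gtp O^h$. Then $O^h/J=V^h$ and $J=\pi J$, so $J$ is also an ideal of $O^h[1/\pi]$, with quotient $K^h$. Whether a pair is henselian depends only on its ideal, viewed as a non-unital ring \cite[Tag~09XI]{Stacks}. Hence $(O^h[1/\pi],J)$ is henselian, and $C\to K^h$ lifts to $C\to O^h[1/\pi]$. The image lies in the preimage of $V^h$, which is $O^h$. By finite presentation, this homomorphism comes from an \'etale neighborhood of some $z_Z$, a contradiction.

So some $Z$ has no bad points. Since $Z$ is proper over $A^h$, all its closed points lie in $Z_s$, and the required lifts exist everywhere. Finally, any covering is dominated by a torsor under a finite group, and the lifting property passes to dominating models.
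\end{proof}

Next we use the tameness theorem of \cite[\S2]{temtame}. It states that if a valued field of residue characteristic $p$, of any height, has no non-trivial finite extension of $p$-power degree, then all its algebraic extensions are tame.

\begin{prop}\label{tameprop}
Let $B$ be a torsor over $A^h[1/\pi]$ under a finite group $H$. There is a covering $B'$ of $p$-power degree and an equivariant model of $B\otimes B'$ on which $H$ acts tamely.
\end{prop}
\begin{proof}
Let $\Lambda$ be the set of powers of $p$, and let $Z$ run over the equivariant models of the coverings $B\otimes B_i$. The action on $Z_\eta$ is free. It therefore suffices to find, for each $\gamma\in H$ of order $p$, a model $Z$ such that the fixed locus of $\gamma$ in $Z_s$ is empty.

If there is none, choose a compatible family of points in these fixed loci, and apply Lemma~\ref{vallem}. Then $\gamma$ preserves $V$ and acts trivially on its residue field. Since $B\otimes B_\infty$ is an $H$-torsor over $B_\infty$, the field $K'=\Frac(V)$ is Galois over $K$, and $\gamma$ acts non-trivially on it.

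Passing to completions, we see that $\gamma$ is an element of order $p$ in the inertia group of $\widehat{K'}/\widehat K$ for the valuation ring $\widehat V$. But $\widehat K$ has no non-trivial extension of $p$-power degree by Lemma~\ref{closedlem}. This contradicts the tameness theorem.
\end{proof}

\section{The algebraic case}\label{algsec}

\subsection{Towers of nodal curves}

\subsubsection{Stable modifications}\label{stabsec}
Let $C\to T$ be a flat morphism of admissible schemes whose fibers have pure dimension one, and assume that $C_\eta\to T_\eta$ is smooth. A \emph{stable modification} is an $\eta$-modification $C'\to C$ such that $C'\to T$ is a nodal curve and $\omega_{C'/T}$ is ample over $C$; see \cite[Theorem~1.1]{temst}. This notion is compatible with admissible base changes.

A stable modification exists after base change to a $\tau$-covering of $T$ \cite[Theorem~2.3.3]{temrz}. Over a normal base it is unique up to unique isomorphism \cite[Corollary~1.3]{temst}. Therefore, when $T$ is normal:
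\begin{itemize}
\item[(a)] If a stable modification exists \'etale-locally on $T$, it exists over $T$. Uniqueness gives a descent datum, which is effective because $\omega$ is relatively ample.
\item[(b)] Any group acting compatibly on $C$ and $T$ acts on the stable modification.
\end{itemize}

\subsubsection{The induction}
We call an admissible scheme $X$ a \emph{nodal tower} if there is a sequence of nodal curves $X=X_d\to\dots\to X_0=S$ that are smooth on generic fibers.

\begin{prop}\label{towerprop}
Let $X$ be a quasi-projective admissible scheme with an action of a finite group $G$ that is free on $X_\eta$. Let $X\to\bfA^{d-1}_S$ be a $G$-invariant morphism whose generic fiber is smooth of pure relative dimension one.

After shrinking $\bfA^{d-1}_S$, there exist a finite group $H$, a nodal tower $X'$ with an action of $G\times H$, and a projective morphism $X'\to X$ that is $G$-equivariant and $H$-invariant, such that $X'_\eta\to X_\eta$ is finite \'etale and $G\times H$ acts freely on $X'_\eta$. In addition, one can achieve either one of the following:

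(a) $X'_\eta/H=X_\eta$.

(b) The degree of $X'_\eta/H\to X_\eta$ is a power of $p$, and $G\times H$ acts tamely on $X'$ provided that $G$ acts tamely on $X$.
\end{prop}
\begin{proof}
We induct on $d$. If $d=1$, then any $\tau$-covering of $S$ has a section. So we can take $H=1$ and let $X'$ be the stable modification of $X$. Assume that $d\ge2$ and put $Y=\bfA^{d-1}_S$.

Step 1. {\it Flattening.} By \cite[I.5.7.9]{RG} there is an admissible blow-up $Y_0\to Y$ such that the strict transform $C$ of $X$ is flat over $Y_0$. The group $G$ acts on $C$ over $Y_0$. The fibers of $C\to Y_0$ have pure dimension one. Indeed, the Cohen--Macaulay locus is open and dense in every fiber, the relative dimension is locally constant on it, and $C_\eta$ is dense in $C$. Choose a $\tau$-covering $W\to Y_0$ over which $C$ has a stable modification.

Step 2. {\it The covering of the base.} Apply Proposition~\ref{splitprop} to $W\to Y$, obtaining a torsor $B$ under a finite group $H_1$. In case (a) put $B'=A^h[1/\pi]$, and in case (b) take $B'$ from Proposition~\ref{tameprop}. Choose a normal equivariant model $Z$ of $B\otimes B'$ that dominates $Y_0$ and the models provided by these propositions. Then $Z\to Y_0$ lifts to $W$ \'etale-locally, and in case (b) the action of $H_1$ on $Z$ is tame.

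After shrinking $Y$, we may regard $Z$ as an admissible scheme, projective over $Y$, with the same properties. By \S\ref{stabsec}, the curve $C\times_{Y_0}Z\to Z$ has a stable modification $C'$, on which $G\times H_1$ acts.

Step 3. {\it End of proof.} The scheme $Z_\eta$ is \'etale over $\bfA^{d-1}_k$. So the induction assumption applies to $Z$, the group $H_1$ and the projection $Z\to\bfA^{d-2}_S$. It requires a shrinking of $\bfA^{d-2}_S$, which induces a further shrinking of $Y$. We obtain a nodal tower $Z'\to Z$ with an action of $H=H_1\times H_2$. Then $X'=C'\times_ZZ'$ is a nodal tower with an action of $G\times H$, and
$$X'_\eta=X_\eta\times_{Y_\eta}Z'_\eta.$$

In case (a) we have $Z'_\eta/H=Z_\eta/H_1=Y_\eta$. In case (b) both morphisms $Z'_\eta/H\to Z_\eta/H_1\to Y_\eta$ have $p$-power degree. Finally, the inertia group of a point of $X'$ is contained in the product of the inertia groups of its images in $X$ and $Z'$. This gives the assertions on freeness and tameness.
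\end{proof}

\subsection{Toroidal models}

\subsubsection{Definitions}
Put $\Gamma=\log|k^\times|$. A \emph{$\Gamma$-polytope} is a bounded set $\Delta\subset\bfR^d$ defined by finitely many inequalities $\langle m,r\rangle\le c$ with $m\in\bfZ^d$ and $c\in\Gamma$. Let $\kcirc[\Delta]\subseteq k[t_1^{\pm1},\dots,t_d^{\pm1}]$ be spanned by the monomials $at^m$ such that $\log|a|+\langle m,r\rangle\le0$ on $\Delta$. This is a normal admissible $\kcirc$-algebra. We call an admissible scheme $X$ \emph{strictly toroidal} if every point of $X_s$ has a Zariski neighborhood that is \'etale over some $\Spec(\kcirc[\Delta])$.

The basic examples are the schemes
\begin{equation}\label{sseq}
\Spec\big(\kcirc[t_0,\dots,t_d]/(t_0\cdots t_m-\varpi)\big),\qquad 0\neq\varpi\in\kcirc.
\end{equation}
A scheme is \emph{strictly semistable} if it is Zariski-locally \'etale over a scheme \eqref{sseq}. It is \emph{polystable} if it is \'etale-locally \'etale over a product of such schemes. The same terms apply to formal schemes.

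\subsubsection{Two known results}\label{knownsec}
The first is Gabber's modification theorem \cite[X, Theorem~1.1]{IT}. Let $(X,D)\to(T,E)$ be a log smooth morphism of log regular, separated, noetherian, quasi-excellent schemes. Let a finite group $G$ act on $(X,D)$ over $T$, tamely on $X$ and freely on $X\setminus D$. Then there is an equivariant projective modification $h\colon X'\to X$ such that $(X'/G,h^{-1}(D)/G)$ is log smooth over $(T,E)$. The morphism $h$ is the one constructed in \cite[VIII]{IT}. Its centers lie over $D$, so it is an isomorphism over $X\setminus D$.

The second is \cite[Theorem~5.2.16]{ALPT}. It implies that a log smooth admissible $S$-scheme whose log structure is trivial on the generic fiber has a polystable $\eta$-modification. We need this only for the assertions about polystability.

\begin{prop}\label{torprop}
Let $X$ be a quasi-projective nodal tower with an action of a finite group $G$ that is tame on $X$ and free on $X_\eta$. Let $X\to T$ be a $G$-invariant projective morphism to an admissible scheme. Then there is a strictly toroidal scheme $X'$, projective over $T$, with $X'_\eta=X_\eta/G$. Moreover, $X'$ has a polystable $\eta$-modification.
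\end{prop}
\begin{proof}
Step 1. {\it Descent to a regular base.} The tower, the action and the morphism to $T$ descend to a finitely generated subring $R_0\subset\kcirc$ containing $\pi$. Enlarging $R_0$, we may assume that the curves of the tower are nodal, that they are smooth over $R_0[1/\pi]$, and that the action is tame, and free over $R_0[1/\pi]$.

By \cite[Theorems 4.1 and 8.2]{dJ} there is an alteration $S_1\to\Spec(R_0)$ such that $S_1$ is regular and the zero set of $\pi$ is a strict normal crossings divisor. As $k$ is algebraically closed, $S\to\Spec(R_0)$ lifts to $S_1$. Replace $S_1$ by an affine neighborhood of the image of $S$, and let $X_1$ be the pullback of the descended tower.

Give each level of the tower the log structure of functions that are invertible where $\pi\neq0$. At a non-smooth point, a nodal curve has an \'etale-local equation $uv=a$. Here $a$ is invertible where $\pi\neq0$, so it belongs to the log structure of the base. It follows inductively that all levels are log regular and log smooth over $S_1$; compare \cite[VI, 1.9]{IT}.

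Step 2. {\it The quotient.} Apply Gabber's theorem to $X_1\to S_1$ and divide by $G$. Then apply a log blow-up that makes the log structure Zariski \cite[\S5]{Niz}. We obtain a log smooth $S_1$-scheme $X_2$ that coincides with $X_1/G$ where $\pi\neq0$. Let $X'$ be the normalization of the closure of the generic fiber in $X_2\times_{S_1}S$. It is projective over $T$, and $X'_\eta=X_\eta/G$.

Step 3. {\it \'Etale charts.} Let $x\in X'_s$ be a closed point, and choose a chart $Q=\bfN^r$ of $S_1$ at its image. By \cite[Theorem~3.5]{Kato}, \'etale-locally at the image of $x$ the scheme $X_2$ is \'etale over $S_1\times_{\Spec\bfZ[Q]}\Spec\bfZ[P]$. Here $P\supseteq Q$ is a chart and the torsion of $P^\gp/Q^\gp$ has order prime to $p$. The log structure is trivial where $\pi\ne0$. So, after localizing $P$, we may assume that every element of $P$ divides an element of $Q$.

Let $t_1,\dots,t_d\in P^\gp$ lift a basis of $P^\gp/Q^\gp$ modulo torsion. The generic fiber of $\Spec(\kcirc\otimes_{\bfZ[Q]}\bfZ[P])$ is a disjoint union of tori with coordinates $t_j$. On each torus the generators of $P$ become monomials $a_it^{m_i}$, and the $m_i$ generate $\bfZ^d$ as a monoid. Hence the inequalities $\log|a_i|+\langle m_i,r\rangle\le0$ define a $\Gamma$-polytope $\Delta$. By Farkas' lemma, the integral closure of $\kcirc[a_it^{m_i}]$ is $\kcirc[\Delta]$.

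Normalization commutes with \'etale base change, so an \'etale neighborhood of $x$ is \'etale over some $\Spec(\kcirc[\Delta])$. This also identifies $X'$ with the saturated base change of $X_2$ to $S$. Thus $X'$ is log smooth over $S$, and it has a polystable $\eta$-modification by \S\ref{knownsec}.

Step 4. {\it Zariski charts.} Put $\calO=\calO_{X',x}$, with maximal ideal $\mathfrak m$. Its residue field is algebraically closed. As the log structure of $X_2$ is Zariski, $t_j=v_jt'_j$ with $t'_j\in\calO[1/\pi]^\times$ and $v_j\in(\calO^h)^\times$. Multiplying $t'_j$ by a unit of $\calO$, we arrange that $v_j\equiv1$ modulo $\mathfrak m^2\calO^h$.

If $at^m\in\kcirc[\Delta]$, then $at'^m$ lies in $\calO^h\cap\calO[1/\pi]=\calO$. So the $t'_j$ define a morphism from a Zariski neighborhood of $x$ to $\Spec(\kcirc[\Delta])$. On the completed local rings of the closed fibers, it agrees modulo $\mathfrak m^2$ with the isomorphism given by the $t_j$. Hence it is a surjection between isomorphic noetherian rings, and so an isomorphism. By the fiber criterion the morphism is \'etale at $x$.
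\end{proof}

\subsection{Construction of a fibration}
We first make independent one-forms exact.

\begin{lem}\label{exactlem}
Let $X=\Spec(A)$ be admissible with $X_\eta$ smooth, and let $\omega_1,\dots,\omega_e$ be everywhere independent one-forms on $X_\eta$. After shrinking $X$, there is a finite admissible $X$-scheme $X_1$ such that $(X_1)_\eta\to X_\eta$ is \'etale of $p$-power degree and $X_1$ has a morphism to $\bfA^e_S$ with smooth generic fiber.
\end{lem}
\begin{proof}
Scaling the forms, write $\omega_j=\sum_ia_{ij}d\phi_i$ with $a_{ij},\phi_i\in A$. Choose vector fields $\partial_1,\dots,\partial_e$ on $X_\eta$ with $\omega_j(\partial_l)=\delta_{jl}$, and choose $0\ne c\in\kcirc$ with $c\partial_l(A)\subseteq A$ for all $l$. Take $\veps\in k$ with $0<|\veps|<|c|$, and a power $q>1$ of $p$ with $|q|\le|\veps|^2$. Put
$$A_1=A[y_{ij}]/(y_{ij}^q-\veps y_{ij}-a_{ij}),\qquad u_j=\sum_iy_{ij}^q\phi_i.$$

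The elements $w_{ij}=1-\veps^{-1}qy_{ij}^{q-1}$ are congruent to $1$ modulo $\veps$, so they become units after shrinking $X$. Then $A_1[1/\pi]$ is \'etale over $A[1/\pi]$, and $dy_{ij}=-(\veps w_{ij})^{-1}da_{ij}$. Therefore
$$du_j=\omega_j+\veps\sum_iy_{ij}\,d\phi_i-\frac q\veps\sum_i\phi_iy_{ij}^{q-1}w_{ij}^{-1}\,da_{ij}.$$
It follows that $\partial_lu_j\in\delta_{jl}+\frac\veps cA_1$. After one more shrinking, $\det(\partial_lu_j)$ is a unit, and $(u_1,\dots,u_e)$ is the required morphism.
\end{proof}

Such forms can always be obtained on a ramified covering.

\begin{prop}\label{parprop}
Let $X$ be a smooth affine $k$-variety of pure dimension $d\ge1$. There is a finite flat surjective morphism $X'\to X$ such that $X'$ is smooth and $\Omega_{X'}$ is free.
\end{prop}
\begin{proof}
By Suslin's cancellation theorem \cite{Sus}, a stably free bundle of rank $d$ on a $d$-dimensional affine variety over an algebraically closed field is free. So it suffices to achieve $[\Omega]=d$ in $K_0$. We write $L$ for the class of a line bundle $L$. On an affine variety of dimension $d$, any line bundle is generated by $d+1$ sections, so the Koszul complex gives $(L-1)^{d+1}=0$.

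Step 1. {\it Reduction to line bundles.} Write $\Omega_X\oplus E=\calO^n$, and let $Z\to X$ be the fiber product of the full flag bundles of $\Omega_X$ and $E$. On $Z$ the bundle $\calO^n$ has a filtration with line bundle quotients $L_1,\dots,L_n$. The class of $\Omega_Z$ is a sum of monomials $L^\lambda$, $\lambda\in\bfZ^n$. Since $X$ is affine, some monomial is very ample.

Cut $Z$ by general hypersurfaces of large degree in the corresponding embedding. By \cite[Lemma~3.1]{KV} and Bertini's theorem, we reach a smooth complete intersection that is finite and surjective over $X$, hence flat. Replacing $X$ by it, we may assume that $[\Omega_X]-d$ is an integral linear combination of the classes $L^\lambda-1$.

The elementary symmetric functions of $L_1,\dots,L_n$ are the classes of the exterior powers of $\calO^n$. So any symmetric Laurent polynomial takes the same value at $(L_1,\dots,L_n)$ as at $(1,\dots,1)$. In particular,
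\begin{equation}\label{orbiteq}
\sum_{w\in S_n}L^{w\lambda}=n!\qquad\text{for all }\lambda\in\bfZ^n.
\end{equation}

Step 2. {\it Two finite flat coverings with smooth source.}

($\alpha$) Let $M$ be a line bundle, and let $y$ be the tautological section on the total space of $M^{-1}$. The expressions $s_0y^p+s_1y^{p-1}+\dots+s_p$, with $s_0\in k$ and $s_i\in\Gamma(X,M^{-i})$, contain a finite-dimensional linear system that embeds the total space. A general member is smooth, and finite flat over $X$. Passing to it adds $M-M^p$ to $[\Omega]$.

($\beta$) Let $L$ be a line bundle, let $a$ be prime to $p$, and let $r>d$. Choose $r$ general sections of $L^{-1}$. Their zero divisors cross transversally and have no common point, so they define a morphism $X\to\bfP^{r-1}$. Pull back the covering $\bfP^{r-1}\to\bfP^{r-1}$ that raises the coordinates to the $a$-th power. The result is smooth, and on it $L=M^a$, where $M$ is the pullback of $\calO(-1)$. By the Euler sequence, this adds $r(M-L)$ to $[\Omega]$.

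Step 3. {\it Cancellation.} Put $D=\bfZ[t^{\pm1}]/(t-1)^{d+1}$ and $I=(t-1)D$, and let $\psi$ be the endomorphism $t\mapsto t^p$ of $D$. It acts on $I^j/I^{j+1}$ as $p^j$. Hence $NI\subseteq(\psi-1)I$, where $N=\prod_{j=1}^d(p^j-1)$. The integer $a=N^d$ is prime to $p$. Also $N$ divides $\binom aj$ for $1\le j\le d$, so $t^a-1\in NI$.

Consider one term $c(L-1)$ of $[\Omega_X]-d$, where $L=L^\lambda$. Apply ($\beta$) with this $a$ and with $r$ divisible by $N$. The term is replaced by the value at $t=M$ of
$$c(t^a-1)+r(t-t^a)\in NI.$$
Write this element as $\psi(b)-b$ with $b\in D$. The subring $\bfZ[t^{\pm a}]$ has finite index in $D$. Therefore $b$ is a combination of powers of $t$ with non-negative coefficients, plus an integral combination of powers of $t^a$.

So our term is a sum of classes $M^{ip}-M^i$ and $\pm(L^{ip}-L^i)$. The negative signs can be removed, because \eqref{orbiteq} gives
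$$-(L^{ip\lambda}-L^{i\lambda})=\sum_{w\neq1}\big((L^{iw\lambda})^p-L^{iw\lambda}\big).$$
Treating all terms in this way, we get $[\Omega]-d=\sum_j(M_j^p-M_j)$ for some line bundles $M_j$. It remains to apply ($\alpha$) to each $M_j$.
\end{proof}

\subsection{Algebraic uniformization by finite coverings}

\begin{theor}\label{mainth}
Let $X$ be an affine admissible scheme such that $X_\eta$ is smooth of pure dimension $d\ge1$, and let $\widetilde X\to X$ be a projective $\eta$-modification. After shrinking $X$, there is a projective morphism $X'\to\widetilde X$ such that $X'$ is strictly toroidal and has a polystable $\eta$-modification, and $f\colon X'_\eta\to X_\eta$ is finite, flat and surjective. Moreover:

(i) If $X_\eta$ has $d-1$ everywhere independent one-forms, then $f$ can be chosen \'etale of $p$-power degree.

(ii) If $X_\eta$ has a smooth morphism to $\bfA^{d-1}_k$, then $f$ can be chosen to be a torsor under a finite group.
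\end{theor}
\begin{proof}
We may replace $X$ by a finite admissible $X$-scheme $X_1$ whose generic fiber is a covering of the desired type. Then $\widetilde X$ is replaced by the closure of the generic fiber in $\widetilde X\times_XX_1$.

Any finite $X_\eta$-scheme extends to a finite admissible $X$-scheme. So Proposition~\ref{parprop} reduces the general assertion to (i). In case (i), Lemma~\ref{exactlem} allows us to assume that there is a morphism $X\to\bfA^{d-1}_S$ with smooth generic fiber. In case (ii) such a morphism is obtained by scaling the coordinates.

Apply Proposition~\ref{towerprop} to $\widetilde X$ with $G=1$. In case (i), use part (b) and then apply Proposition~\ref{torprop} to the resulting tower with the group $H$. In case (ii), use part (a) and then apply Proposition~\ref{torprop} with the trivial group.
\end{proof}

\section{The formal and analytic cases}\label{ansec}

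\subsection{Semistable domains}
The following lemma passes from toroidal models to semistable ones. The idea of covering a polytope by overlapping simplices appears in the introduction of \cite{Tem}. Here $\Gamma$ is any non-zero $\bfQ$-subspace of $\bfR$.

\begin{lem}\label{simplexlem}
Any $\Gamma$-polytope $\Delta$ is a finite union of simplices $v+\lambda\Sigma$, where $v\in\Gamma^d$, $0<\lambda\in\Gamma$, and $\Sigma$ is a unimodular lattice simplex.
\end{lem}
\begin{proof}
Fix $0<\lambda_0\in\Gamma$ and let $r\in\Delta$. The defining inequalities that are equalities at $r$ cut out an affine subspace $F$, in which $F\cap\Gamma^d$ is dense. Choose a cube $C$ with center $v\in F\cap\Gamma^d$ and side in $\bfQ\lambda_0$ that contains $r$ in its interior. Take it so small that the remaining inequalities hold on $C$.

Then $\lambda_0^{-1}((\Delta\cap C)-v)$ is a rational polytope. By \cite[III.4.1]{KKMS}, some multiple of it has a unimodular triangulation. Thus a neighborhood of $r$ in $\Delta$ is a finite union of simplices of the required form. We conclude by compactness.
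\end{proof}

For such a simplex $\sigma$, a monomial change of coordinates identifies $\Spec(\kcirc[\sigma])$ with an open subscheme of a scheme \eqref{sseq}.

\subsection{The global theorem}
From now on, $k$ is complete and non-trivially valued, of residue characteristic $p>0$.

\begin{theor}\label{berth}
Let $X$ be a quasi-smooth strictly $k$-affinoid space of pure dimension $d\ge1$, and let $\gtX$ be an admissible formal model of $X$. There exist a finite extension $l/k$ and a finite flat surjective morphism $f\colon X'\to X_l$ with the following properties. The space $X'$ is quasi-smooth, it has a polystable formal model that maps to $\gtX\otimes_{\kcirc}l^\circ$, and it is a finite union of affinoid domains with strictly semistable affine formal models. Moreover:

(i) If $X$ has $d-1$ everywhere independent one-forms, then $f$ can be chosen \'etale of degree a power of $p$.

(ii) If $X$ has a quasi-smooth morphism to $\bfA^{d-1}$, then $f$ can be chosen to be a torsor under a finite group.
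\end{theor}
\begin{proof}
Step 1. {\it Algebraization.} By Elkik's theorem, in the form of \cite[Theorem~3.1.3]{Tem}, $X$ is the generic fiber of the completion of an affine admissible $\kcirc$-scheme $\calX$ with smooth generic fiber. The model $\gtX$ is dominated by an admissible formal blow-up of $\widehat\calX$. The latter is the completion of an admissible blow-up $\widetilde\calX\to\calX$.

If a closed subset of $\calX_\eta$ contains no point of $X$, then its closure misses $\calX_s$, and a shrinking removes it. So we may assume that $\calX_\eta$ has pure dimension $d$.

Algebraic functions and forms are dense in those on $X$, and being everywhere independent on an affinoid space is preserved by small perturbations. In case (i) we may therefore take the forms to be algebraic and, after shrinking, independent on all of $\calX_\eta$. Similarly, in case (ii) we may assume that $\calX_\eta$ is smooth over $\bfA^{d-1}_k$.

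Step 2. {\it The covering.} Apply Theorem~\ref{mainth} over an algebraic closure $K$ of $k$. We obtain a strictly toroidal scheme $\calX'$ and a polystable $\eta$-modification $\calX''\to\calX'$. Cover $\calX'_s$ by finitely many affine opens $U_i$, each \'etale over some $\Spec(K^\circ[\Delta_i])$. Write $\Delta_i=\bigcup_j\sigma_{ij}$ as in Lemma~\ref{simplexlem}, and put
$$U_{ij}=U_i\times_{\Spec(K^\circ[\Delta_i])}\Spec(K^\circ[\sigma_{ij}]).$$
These schemes are affine and strictly semistable.

All these data, including the shrinking and the charts, are of finite presentation. They descend, with their stated properties, to $l^\circ$ for some finite extension $l/k$.

Step 3. {\it Completion.} Let $X'$ be the generic fiber of the completion of $\calX'$. Since $\calX'$ is proper over the shrinking of $\calX\otimes l^\circ$, the morphism $f\colon X'\to X_l$ is the restriction to $X_l$ of the analytified covering of generic fibers. So it has the asserted properties, and the completion of $\calX''$ is the required polystable model.

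The generic fiber of $\widehat U_{ij}$ is the affinoid domain of $(\widehat U_i)_\eta$ on which $(\log|t_1|,\dots,\log|t_d|)\in\sigma_{ij}$. These domains cover $X'$.
\end{proof}

\begin{rem}
The hypothesis of (i) is inherited by finite \'etale coverings. Hence, for such an $X$ and up to finite extensions of $k$, the finite \'etale coverings that have a polystable model are cofinal among all finite \'etale coverings.
\end{rem}

\subsection{Application to local uniformization}

\begin{cor}\label{localcor}
Let $X$ be a compact quasi-smooth strictly $k$-analytic space. There exist a finite extension $l/k$, a finite covering of $X$ by strictly affinoid domains $V_i$, and finite \'etale coverings $V'_i\to(V_i)_l$ of $p$-power degree, such that each $V'_i$ has a polystable formal model and is a finite union of affinoid domains with strictly semistable affine formal models.

If every point of $X$ has a strictly affinoid neighborhood, then the $V_i$ can be chosen so that their interiors cover $X$.
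\end{cor}
\begin{proof}
The space $X$ is a finite union of strictly affinoid domains, so it suffices to prove the last assertion. Each point has a strictly affinoid neighborhood of pure dimension on which $\Omega_X$ is free. By compactness, the interiors of finitely many such neighborhoods cover $X$. Apply Theorem~\ref{berth}(i) to each of them; those of dimension zero are split by a finite extension of $k$. Finally, choose a common field $l$.
\end{proof}

The disjoint union of the semistable domains in the corollary is a quasi-\'etale covering of $X_l$, which recovers \cite[Theorem~3.4.1]{Tem} in positive residue characteristic.

\end{document}
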